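# An exact formula for the Kodaira dimension of a fibre space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f\colon X\to Y$ be a fibration of smooth complex projective varieties with general fibre $F$ and $\kappa(Y)\ge 0$. We prove that
$$\kappa(X)=\kappa(F)+\kappa(Y,\det f_*\omega_X^{\otimes m})$$
for every $m\ge2$ for which the direct image is nonzero. This proves Meng's conjecture, a sharpening of the Iitaka conjecture to an equality, in a stronger form than he proposed. The formula follows from a structure theorem for pluricanonical direct images and extends to klt pairs. We also show that the canonical ring of $F$ is finite over that of $X$. The proof does not use abundance.

## 1. Introduction

We work over $\mathbb C$. A *fibration* is a surjective morphism of normal projective varieties with connected fibres. We write $\det$ for the reflexive determinant.

Let $f\colon X\to Y$ be a fibration of smooth varieties with general fibre $F$. Iitaka conjectured that $\kappa(X)\ge\kappa(F)+\kappa(Y)$. Meng [Me, Conjecture 1.8] predicted the exact value: if $\kappa(Y)\ge0$, then
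$$\kappa(X)=\kappa(F)+\kappa\bigl(Y,\det f_*\omega_X^{\otimes m}\otimes\omega_Y\bigr)$$
for sufficiently divisible $m$ with $f_*\omega_X^{\otimes m}\neq0$.

### Previous results

Meng proved this equality when $Y$ has maximal Albanese dimension, and deduced it from Viehweg's work when $Y$ is of general type [Me, Theorems 1.9 and 1.10]. To my knowledge these are the only bases for which it was known.

Iitaka's inequality was proved in major cases by Viehweg [Vi], Kawamata [Ka85], Kollár [Ko87], Kovács–Patakfalvi [KP], Cao–Păun [CP] and Hacon–Popa–Schnell [HPS]. Preprints of OpenAI from 2026 prove it in general [O1, O4]. They also prove Viehweg's refinement involving the variation [O2], and an upper bound in terms of the smooth locus of $f$ [O3].

The preprint [O2] further constructs a subfield of $\mathbb C(Y)$ of transcendence degree $\kappa(X)-\kappa(F)$, over whose algebraic closure the fibre is birationally defined. That subfield is obtained from the Iitaka fibration of $X$ itself. Meng's problem is to compute $\kappa(X)-\kappa(F)$ from a single line bundle on $Y$.

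### New results

**Theorem A.** *Let $f\colon X\to Y$ be a fibration of smooth projective varieties with general fibre $F$ and $\kappa(Y)\ge0$. For every $m\ge2$ with $f_*\omega_X^{\otimes m}\ne0$,*
$$\kappa(X)-\kappa(F)=\kappa\bigl(Y,\det f_*\omega_X^{\otimes m}\bigr)=\kappa\bigl(Y,\det f_*\omega_X^{\otimes m}\otimes\omega_Y\bigr).$$

Thus Meng's conjecture holds, no divisibility of $m$ is needed, and the factor $\omega_Y$ can be dropped. The statement fails for $m=1$ (§6).

The full result needs some notation. Divisors have rational coefficients unless they are called integral or Cartier. Write $A\preceq D$ if $cD-A$ is $\mathbb Q$-linearly equivalent to an effective divisor for some rational $c>0$. In particular, $D\succeq0$ means $\kappa(D)\ge0$.

For $D\succeq0$, let $I(D)$ be the field of ratios of sections of multiples of $D$. It is the function field of the *Iitaka model* of $D$, the base of its Iitaka fibration. Section rings $R(\cdot,D)$ are taken in sufficiently divisible degrees. The generic point of $Y$ is $\eta$.

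**Theorem B.** *Let $(X,\Delta)$ be a projective klt pair and $f\colon X\to Y$ a fibration with $Y$ smooth. Let $N\succeq0$ be a divisor on $Y$, and put $D=K_{X/Y}+\Delta+f^*N$. Assume one of the following:*

* *(i) $\kappa(Y)\ge0$ and $N-K_Y\succeq0$;*
* *(ii) $(X_\eta,\Delta_\eta)$ has a good minimal model.*

*Let $m>1$ be rational, and let $C\sim_{\mathbb Q}mD$ be Cartier with $\mathcal E=f_*\mathcal O_X(C)\neq0$. Put $\lambda=\det\mathcal E$. Then $D\succeq0$, $\lambda\succeq N$, and the following hold.*

1. *$\kappa(X,D)=\kappa(X_\eta,D)+\kappa(Y,\lambda)$.*
2. *$I(\lambda)=I(D)\cap\mathbb C(Y)$. In particular, the Iitaka fibration $Y\dashrightarrow W$ of $\lambda$ is independent of $m$ and $C$.*
3. *Over $\overline{\mathbb C(Y)}$, the canonical model $\operatorname{Proj}R(X_\eta,D)$ is the base change of a variety $V_0$ over $\overline{\mathbb C(W)}$. The geometric generic fibre over $W$ of the Iitaka model of $D$ is birational to a quotient of $V_0$ by a finite group.*
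4. *There are a finite cover $\tau\colon Y'\to Y$ with $Y'$ normal, a dominant rational map $t\colon Y'\dashrightarrow T$ to a smooth projective variety, a big sheaf $\mathcal B$ on $T$, and a generic isomorphism*
$$t^*\mathcal B\hookrightarrow\tau^*\mathcal E$$
*defined outside codimension two. At the generic point of each prime divisor that dominates $T$, this map is either an isomorphism or zero modulo the maximal ideal.*
5. *$R(X_\eta,D)$ is finite over the $\mathbb C(Y)$-algebra generated by $R(X,D)$.*

The main case is (i) with $N=K_Y$, so that $D=K_X+\Delta$. There, (5) says that the canonical model of a very general fibre maps to the canonical model of $(X,\Delta)$ by a finite morphism. Part (4) is a birational substitute for the Chen–Jiang decomposition on abelian varieties [LPS], on which Meng's proof rests.

In case (ii) the base is arbitrary. For example, if $X$ is smooth, $m\ge2$ and $f_*\omega_{X/Y}^{\otimes m}\ne0$, it gives
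$$\kappa(X,K_{X/Y})=\kappa(F)+\kappa(Y,\det f_*\omega_{X/Y}^{\otimes m}).$$
The results announced in [O5, O6] would make (ii) automatic. We do not use them.

### Method and attribution

The new part of the proof is §3, together with the rounding estimate in Proposition 4.1. We descend $C$ to a stable family of maximal variation and compare the two direct images one divisor at a time. The dichotomy in (4) then shows that one determinant detects every divisor of $Y$ that contributes to $\kappa(D)$.

The reduction in §4 uses the canonical bundle formula of Fujino–Mori [FM]. It also uses two ideas from [O1, O4]: adjoint positivity of Hodge lines, and an interpolation argument. We claim no novelty for these. We prove them in the form needed, so that Theorems A and B rest only on published results.

## 2. Preliminaries

We use the following standard facts for a Weil divisor $D\succeq0$ on a normal projective variety.

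* A rational function lies in $I(D)$ if and only if each of its polar prime divisors is $\preceq D$.
* $I(D)$ is algebraically closed in the function field and has transcendence degree $\kappa(D)$.
* If $\pi$ is a finite cover, then $A\preceq D$ if and only if $\pi^*A\preceq\pi^*D$. Moreover $I(\pi^*D)$ is the algebraic closure of $I(D)$ in the larger function field.

We also use that a divisorial valuation restricts on a function subfield to either the trivial valuation or a multiple of a divisorial one.

A nonzero torsion-free sheaf $\mathcal B$ on a smooth projective variety is *big* if $(\operatorname{Sym}^a\mathcal B)^{**}\otimes A^{-1}$ is generically globally generated for some $a>0$ and some ample line bundle $A$. A nonzero weakly positive sheaf tensored with an ample line bundle is big. A sheaf with a big subsheaf of the same rank is big, and a big sheaf has big determinant. On a point, the zero divisor counts as ample.

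We cite three results.

**(WP) Weak positivity** [Vi, Theorem III], [Fu, Theorem 1.1]. Let $p\colon Z\to S$ be a fibration of smooth varieties. Let $B$ have simple normal crossing (snc) support and coefficients in $[0,1)$. Then $p_*\mathcal O(q(K_{Z/S}+B))$ is weakly positive whenever $q\ge1$ and $qB$ is integral. So is $p_*\mathcal O(C)$ for every integral $C\sim_{\mathbb Q}K_{Z/S}+B$, by Viehweg's theorem applied to a cyclic cover.

**(KP) Stable families** [KP, §6 and Theorem 8.1], [Ko23]. Let $(V,\Theta_V)$ be a geometrically integral projective klt pair over a function field $\mathbb K$, with $K_V+\Theta_V$ ample. Then there are a finite extension $\mathbb K'/\mathbb K$, a smooth projective $T$ with $\mathbb C(T)\subset\mathbb K'$, and a family of stable pairs $u\colon(U,\Theta_U)\to T$ of maximal variation, such that $(U,\Theta_U)_{\mathbb K'}\cong(V,\Theta_V)_{\mathbb K'}$.

For any such family, put $H=K_{U/T}+\Theta_U$. Then $u_*\mathcal O(qH)$ is big for sufficiently divisible $q$. Since $H$ is $u$-ample, it follows that $H$ is big. It also follows that, for some ample divisor $A$ on $T$, a multiple of $H-u^*A$ has no base points on the generic fibre.

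**(CB) The canonical bundle formula** [Am04], [Ko07, §§8.3–8.5]. Let $g\colon X\to Z$ be a fibration of smooth varieties. Let $\Psi$ be a divisor, not necessarily effective, with $K_X+\Psi\sim_{\mathbb Q}g^*D_0$. Suppose that on the generic fibre $\Psi$ has snc support, has coefficients $<1$, and satisfies $h^0(\lceil-\Psi\rceil)=1$. Then
$$D_0\sim_{\mathbb Q}K_Z+B+M.$$
The coefficient of a prime divisor $Q$ in $B$ is $1-\operatorname{lct}(X,\Psi;g^*Q)$, computed over the generic point of $Q$.

The class of $M$ depends only on $Z$ and the crepant birational class of the generic fibre. On all sufficiently high snc models of $Z$, it is the canonical extension of a Hodge line in the sense of §5. If the generic fibre is crepant birational to a projective pair with effective boundary, then on such models $M$ is the pullback of a nef and big divisor under a fibration [Am05, Theorem 3.3].

The following consequence of (WP) is standard.

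**Lemma 2.1.** *Let $p\colon Z\to S$ be a fibration of smooth varieties. Let $(Z,B)$ be klt, with $K_Z+B\succeq0$ on the generic fibre. If $K_S+A$ is big, then $K_Z+B+p^*A\succeq0$.*

*Proof.* By flattening, choose a smooth birational model $p_1\colon Z_1\to S_1$ on which every $p_1$-exceptional divisor is exceptional over $Z$. Choose a klt snc boundary $B_1$ such that $K_{Z_1}+B_1$ exceeds the pullback of $K_Z+B$ by an effective exceptional divisor. Let $A_1$ be the pullback of $A$, so that $K_{S_1}+A_1$ is big. By (WP), a multiple of $K_{Z_1/S_1}+B_1+p_1^*(K_{S_1}+A_1)$ has a nonzero section away from the $p_1$-exceptional divisors. Push it forward to $Z$. ∎

## 3. Fibres of log general type

**Theorem 3.1.** *Let $h\colon Z\to Y$ be a fibration of smooth varieties, let $\Theta\ge0$, and put $D=K_{Z/Y}+\Theta$. Assume that $(Z_\eta,\Theta_\eta)$ is klt and that $D$ is big on $Z_\eta$.*

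*(a) We have $D\succeq0$, and conclusion (5) of Theorem B holds for $(Z,D)$.*

*(b) Let $\mu>1$ be rational and $0\le\Phi\le\Theta$. Let $C\sim_{\mathbb Q}\mu D-\Phi$ be integral, with $\mathcal E=h_*\mathcal O_Z(C)\neq0$, and put $\lambda=\det\mathcal E$. Then conclusions (1)–(4) hold. Moreover $\lambda\succeq N$ for every $N\ge0$ on $Y$ with $h^*N\le\Theta$.*

The vertical part of $\Theta$ is only assumed to be effective.

### 3.1. Comparison with a stable family

Put $\mathbb K=\mathbb C(Y)$. Let $(V,\Theta_V)$ be the log canonical model of $(Z_\eta,\Theta_\eta)$, which exists and is klt by [BCHM]. Choose $\mathbb K',T,U,H$ as in (KP). We may enlarge $\mathbb K'$. We may also replace $T$ by a smooth alteration, enlarging $\mathbb K'$ to contain its function field.

Let $\tau\colon Y'\to Y$ and $\pi\colon Z'\to Z$ be the normalizations in $\mathbb K'$ and $\mathbb C(Z)\otimes_{\mathbb K}\mathbb K'$. There are a morphism $Z'\to Y'$ and dominant rational maps
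$$t\colon Y'\dashrightarrow T,\qquad \psi\colon Z'\dashrightarrow U.$$
Both maps are defined in codimension one, so they pull back $\mathbb Q$-Cartier divisors. The fields $\mathbb K'$ and $\mathbb C(U)$ are linearly disjoint over $\mathbb C(T)$ and generate $\mathbb C(Z')$.

For divisible $q$, a rational relative $q$-canonical form $\sigma$ on $U/T$ is a rational section of both $qH$ and $q\pi^*D$. Define $G$ by
$$\operatorname{div}_{Z'}\sigma=\psi^*\operatorname{div}_U\sigma+qG.$$
This divisor is independent of $\sigma$ and is compatible with enlarging $\mathbb K'$. We have
$$\pi^*D\sim_{\mathbb Q}\psi^*H+G.\tag{3.1}$$
On the generic fibre of $Z'\to Y'$, the divisor $G$ is effective and exceptional over $V_{\mathbb K'}$.

Let $E'\subset Z'$ be a prime divisor that does not dominate $Y'$. We attach the following data to it.

* Put $E=\pi(E')$. Let $e$ be the ramification index of $E'$ over $E$, and $\theta$ the coefficient of $E$ in $\Theta$.
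* Write $\operatorname{ord}_E|_{\mathbb K}=k\operatorname{ord}_P$, with $P$ a prime divisor over $Y$. Let $\alpha$ be the log discrepancy of $P$ over $Y$. Thus $\alpha=1$ if $h(E)$ is a divisor, and $\alpha\ge2$ otherwise.
* The restriction of $\operatorname{ord}_{E'}$ to $\mathbb K'$ is a multiple of $\operatorname{ord}_{P'}$ for a divisor $P'$ over $Y'$. Put $U_{P'}=U\times_T\operatorname{Spec}\mathcal O_{P'}$, with closed fibre $U_0$.
* By inversion of adjunction [Kk], the pair $(U_{P'},\Theta_{U_{P'}}+U_0)$ is log canonical. Let $a\ge0$ be the log discrepancy of $E'$ for this pair.

**Lemma 3.2.** *The coefficient of $E'$ in $G$ is*
$$G(E')=a+e(k\alpha-1+\theta).\tag{3.2}$$
*In particular $G\ge0$, and $G$ contains every prime divisor whose image in $Y'$ has codimension at least two.*

*Proof.* Let $\sigma$ generate $\mathcal O(qH)$ at the centre of $E'$ on $U$. Let $\omega$ be a top-degree rational form of $\mathbb K$ with a simple pole along $P$. Its pullback has a simple pole along $P'$.

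By the definition of $a$, the $q$-canonical form $\sigma\otimes\omega^q$ on $Z'$ has order $q(a-1)$ along $E'$. As a section of $\pi^*\omega_Z^{\otimes q}$, it therefore has order $q(a-e)$.

Up to a unit at $P$, a local generator of $\omega_Y$ is $x^\alpha\omega$, where $x$ is a uniformizer at $P$. We have $\operatorname{ord}_{E'}x=ek$. Hence $\sigma$, as a section of $q\pi^*D$, has order $q(a-e+ek\alpha+e\theta)$. ∎

*Proof of Theorem 3.1(a).* Since $G\ge0$, sections of $qH$ give sections of $q\pi^*D$. For suitable $q$ they have no common zero on $V_{\mathbb K'}$. Each is a root of its characteristic polynomial over $\mathbb C(Z)$, whose coefficients lie in $R(Z,D)$. So the elements of positive degree in $R(Z,D)$ have no common zero on $V=\operatorname{Proj}R(Z_\eta,D)$. This proves both assertions. ∎

### 3.2. Descending $C$ to the stable family

Assume now the hypotheses of (b). Let $C_V$ and $\Phi_V$ be the pushforwards to $V$ of $C|_{Z_\eta}$ and $\Phi|_{Z_\eta}$.

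The geometric components of $\Theta_V$ are defined over $\overline{\mathbb C(T)}$, so $\Phi_V$ is defined over that field. For suitable $n$, the same is then true of the class $nC_V\sim n\mu H-n\Phi_V$.

We claim that the class of $C_V$ itself is defined over $\overline{\mathbb C(T)}$. On the smooth locus we have the Kummer sequence
$$H^1_{\text{ét}}(\boldsymbol\mu_n)\to\operatorname{Pic}\xrightarrow{\ n\ }\operatorname{Pic}\to H^2_{\text{ét}}(\boldsymbol\mu_n).$$
Its outer terms do not change under an extension of algebraically closed fields of characteristic zero. Hence both divisibility by $n$ and the $n$-torsion classes descend from $\overline{\mathbb K}$ to $\overline{\mathbb C(T)}$. This proves the claim.

After an alteration of $T$, we therefore have divisors $C_U$ and $\Phi_U$ on $U$, with $0\le\Phi_U\le\Theta_U$ and $C_U$ integral on the generic fibre, such that $\Phi_U=\Phi_V$ and $C_U\sim C_V$ on $V_{\mathbb K'}$. Adding a vertical $\mathbb Q$-divisor to $C_U$, we arrange that
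$$J:=C_U+\Phi_U\sim_{\mathbb Q}\mu H.$$
Under further base changes we pull back the $\mathbb Q$-Cartier divisor $J$, keep $\Phi_U$ horizontal, and set $C_U=J-\Phi_U$.

We make three adjustments, in this order.

1. Blow up $T$ so that the vertical part of $J$ lies over an snc divisor, and so that $t$ maps no prime divisor of $Y'$ into codimension two. For the latter, extract the finitely many valuations of $\mathbb C(T)$ induced by such divisors. This second property survives finite covers of $T$ and $Y'$.
2. By (KP) and Bertini, write $H\sim_{\mathbb Q}u^*A+\Xi$, with $A$ ample, $\Xi\ge0$, and $(U,\Theta_U+(\mu-1)\Xi)$ klt on the generic fibre.
3. Pass to a smooth finite cover of $T$ on which $C_U$ is integral and $(\mu-1)A\sim_{\mathbb Q}A_1$ with $A_1$ integral. Kawamata and Bloch–Gieseker covers achieve this [La, §4.1.B]. Indeed, the fibres of $u$ are reduced, so ramification of order $n$ along a divisor of $T$ multiplies the coefficients of $C_U$ above it by $n$.

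Choose $C'\sim\pi^*C$ whose pushforward to $V_{\mathbb K'}$ is $C_U$. By (3.1),
$$C'+\pi^*\Phi-\psi^*J-\mu G=\tfrac1n\operatorname{div}\chi$$
for some $n$ and some rational function $\chi$. This function has no zeros or poles on $V_{\mathbb K'}$, so it lies in $\mathbb K'$. Enlarge $\mathbb K'$ so that it contains $\chi^{1/n}$ and is Galois over $\mathbb K$. After changing $C'$ in its linear equivalence class, we obtain an equality of divisors
$$C'+\pi^*\Phi=\psi^*J+\mu G.\tag{3.3}$$

Put $\mathcal B=u_*\mathcal O_U(C_U)$. On the generic fibre, $G$ is effective and exceptional over $V_{\mathbb K'}$, and $\lfloor\Phi\rfloor=0$. So (3.3) gives
$$H^0(Z_{\mathbb K'},C')=H^0(V_{\mathbb K'},C_U).$$
This identifies the generic stalks of $\tau^*\mathcal E$ and $t^*\mathcal B$. In particular $\mathcal B\ne0$.

**Lemma 3.3.** *The sheaf $\mathcal B$ is big.*

*Proof.* Let $\rho\colon\widetilde U\to U$ be a log resolution of all the divisors involved. Define $\widetilde\Theta$ and $\widetilde C$ by
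$$K_{\widetilde U}+\widetilde\Theta=\rho^*\bigl(K_U+\Theta_U+(\mu-1)\Xi\bigr),\qquad \widetilde C=\lceil\rho^*J-\widetilde\Theta\rceil .$$
We have $\rho^*J-\widetilde\Theta\sim_{\mathbb Q}K_{\widetilde U/T}+(u\rho)^*A_1$. By (WP), the sheaf $(u\rho)_*\mathcal O(\widetilde C)\otimes\mathcal O(-A_1)$ is weakly positive.

Next,
$$\rho_*\widetilde C=C_U+\lceil\Phi_U-\Theta_U-(\mu-1)\Xi\rceil\le C_U,$$
so $(u\rho)_*\mathcal O(\widetilde C)\subset\mathcal B$. On the generic fibre the coefficients of $\widetilde\Theta$ are $<1$, so $\widetilde C\ge\lfloor\rho^*J\rfloor$ there. The two sheaves therefore have the same rank. ∎

### 3.3. Comparing the direct images

Let $P'\subset Y'$ be a prime divisor. By the first adjustment, $\mathcal B$ is locally free at the image of its generic point. Thus $(t^*\mathcal B)_{P'}$ and $(\tau^*\mathcal E)_{P'}$ are two $\mathcal O_{P'}$-lattices in the same vector space. For a prime divisor $E'\subset Z'$ dominating $P'$, we keep the notation $e,k,\theta,a$. Here $\alpha=1$.

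**Lemma 3.4.** *Regard $s\in\mathcal E\otimes\mathbb K'$ as a rational section of $\pi^*C$. If $\operatorname{ord}_{E'}s>e(k-1)$ for every $E'$ dominating $P'$, then $s\in\mathfrak m_{P'}(\tau^*\mathcal E)_{P'}$.*

*Proof.* Put $P=\tau(P')$. Write $s=\sum c_is_i$, where the $s_i$ form a basis of $\mathcal E_P$ and $c_i\in\mathbb K'$. Suppose that $\operatorname{ord}_{P'}c_1\le0$.

Choose $b\in\mathbb K'$ that is congruent to $1$ modulo $\mathfrak m_{P'}$ and vanishes to high order at the other primes above $P$. Then $bs/c_1$ has order $>e(k-1)$ along every prime divisor of $Z'$ that dominates $P$. Its trace
$$s_0=\sum_i\operatorname{Tr}_{\mathbb K'/\mathbb K}(bc_i/c_1)\,s_i$$
therefore has order $>k-1$ along every $E\subset Z$ dominating $P$. This order is an integer, so it is at least $k$, the multiplicity of $E$ in $h^*P$. Hence $s_0\in\mathfrak m_P\mathcal E_P$.

But the first coordinate of $s_0$ is $\operatorname{Tr}(b)$. Modulo $\mathfrak m_P$, this is the local degree of $P'$ over $P$, which is nonzero. This is a contradiction. ∎

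Let $\Sigma$ be the set of prime divisors $P'\subset Y'$ that dominate $T$ and satisfy $G(E')>0$ for every $E'$ dominating $P'$. It is finite, since $G$ has finitely many components. Call a prime divisor of $Y'$ *special* if it belongs to $\Sigma$ or does not dominate $T$.

**Lemma 3.5.** *If $P'$ is not special, then some $E'$ dominating $P'$ satisfies $G(E')=\theta=0$ and*
$$\operatorname{ord}_{E'}\Bigl(\sum c_i\varphi_i\Bigr)=\min_i\operatorname{ord}_{P'}c_i\tag{3.4}$$
*for all $c_i\in\mathbb K'$ and all $\varphi_i\in\mathbb C(U)$ linearly independent over $\mathbb C(T)$.*

*Proof.* Some $E'$ dominating $P'$ has $G(E')=0$. By (3.2), it has $a=\theta=0$.

Since $P'$ dominates $T$, the closed fibre $U_0$ is a base change of the generic fibre of $u$. In particular it is integral and klt. So $(U_{P'},\Theta_{U_{P'}}+U_0)$ is plt [KM, Theorem 5.50], and $U_0$ is its only divisor of log discrepancy zero. Hence $\operatorname{ord}_{E'}=\operatorname{ord}_{U_0}$.

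The restrictions of the $\varphi_i$ to $U_0$ are linearly independent over the residue field of $P'$. This gives (3.4). ∎

**Proposition 3.6.** *For every $P'$ we have $(t^*\mathcal B)_{P'}\subset(\tau^*\mathcal E)_{P'}$. If $P'\in\Sigma$, then $(t^*\mathcal B)_{P'}\subset\mathfrak m_{P'}(\tau^*\mathcal E)_{P'}$. If $P'$ is not special, the two lattices are equal.*

*Proof.* Let $s$ be a section of $\mathcal B$ near the image of the generic point of $P'$. Over that neighbourhood, $\operatorname{div}s+J$ is effective and $\mathbb Q$-Cartier. Let $E'$ dominate $P'$. By (3.3), (3.2) and $\Phi\le\Theta$, the order of $s$ along $E'$, as a section of $C'$, is at least
$$\mu G(E')-e\theta\ \ge\ (\mu-1)G(E')+e(k-1).$$

For the first assertion, apply Lemma 3.4 to $s$ multiplied by a uniformizer at $P'$. If $P'\in\Sigma$, then $(\mu-1)G(E')>0$ for all these $E'$, so the lemma applies to $s$ itself. This proves the second assertion.

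If $P'$ is not special, take $E'$ from Lemma 3.5. Its valuation is trivial on $\mathbb C(U)$, so by (3.3) it does not occur in $C'$. Write an element of $(\tau^*\mathcal E)_{P'}$ as $\sum c_i\varphi_i$, where the $\varphi_i$ form a basis of the generic stalk of $\mathcal B$. This function is regular along $E'$, so (3.4) gives $c_i\in\mathcal O_{P'}$. ∎

### 3.4. Proof of Theorem 3.1(b)

Lemma 3.3 and Proposition 3.6 prove (4). Taking determinants gives
$$\tau^*\lambda\sim t^*\det\mathcal B+Q,$$
where $Q\ge0$ is supported on special divisors and contains every member of $\Sigma$. Since $\det\mathcal B$ is big, two things follow:

* every special divisor is $\preceq\tau^*\lambda$;
* $\tau^*\lambda$ is $\mathbb Q$-linearly equivalent to an effective sum of special divisors.

Therefore $\mathbb L:=I(\tau^*\lambda)$ is the field generated by the functions on $Y'$ all of whose poles are special. It contains $\mathbb C(T)$.

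If $0\le h^*N\le\Theta$, then by (3.2) every prime divisor above $\operatorname{Supp}N$ is special. Hence $N\preceq\lambda$.

We claim that
$$I(\pi^*D)=\mathbb L\cdot\mathbb C(U).\tag{3.5}$$

*The inclusion $\supset$.* Since $H$ is big, (3.1) shows that a prime divisor of $Z'$ is $\preceq\pi^*D$ whenever it occurs in $G$ or does not dominate $U$. This covers the poles of every function in $\mathbb C(U)$.

Now take a function on $Y'$ with only special poles, and let $E'$ be a pole of its pullback. If the image of $E'$ in $Y'$ has codimension at least two or belongs to $\Sigma$, then $E'$ occurs in $G$. Otherwise $E'$ does not dominate $T$, and hence does not dominate $U$. In each case $E'\preceq\pi^*D$.

*The inclusion $\subset$.* For divisible $q$, write a section of $q\pi^*D$ as $\sum c_i\sigma_i$, where $c_i\in\mathbb K'$ and the $\sigma_i$ form a basis of $H^0(U_{\mathbb C(T)},qH)$. By (3.1) and Lemma 3.5, each $c_i$ is regular along every non-special divisor. So $c_i\in\mathbb L$, and a ratio of two such sections lies in $\mathbb L\cdot\mathbb C(U)$. This proves (3.5).

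Recall that $\mathbb K'$ and $\mathbb C(U)$ are linearly disjoint over $\mathbb C(T)$. Taking transcendence degrees in (3.5) gives $\kappa(D)=\dim Z_\eta+\kappa(\lambda)$, which is (1). Linear disjointness also gives $I(\pi^*D)\cap\mathbb K'=\mathbb L$. Intersecting with $\mathbb K$ gives (2).

Finally, (3.5) identifies $I(\pi^*D)$ with the function field of $U_{\mathbb L}$, and $\mathbb L$ is finite over $\mathbb C(W)=I(\lambda)$. The group $\operatorname{Gal}(\mathbb K'/\mathbb K)$ acts on $I(\pi^*D)$ with fixed field $I(D)$, and it preserves $\mathbb L$. Let $\Gamma$ be the subgroup that acts trivially on $\mathbb L$. By Galois theory,
$$I(\pi^*D)^\Gamma=I(D)\cdot\mathbb L=I(D)\otimes_{\mathbb C(W)}\mathbb L.$$
The action of $\Gamma$ on $U_{\mathbb L}$ is biregular, since it is so on $U_{\mathbb K'}=V_{\mathbb K'}$. This proves (3), with $V_0=U_{\overline{\mathbb L}}$. ∎

## 4. Proof of Theorems A and B

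Assume the hypotheses of Theorem B. We may take $N$ effective. Since $\mathcal E\neq0$, we may take $C$ effective on $X_\eta$. We use $C/m$ as the representative of $D$.

We may pass to any log resolution $\rho\colon X_1\to X$, as follows. Write $K_{X_1}+\Delta_0=\rho^*(K_X+\Delta)+E$, where $\Delta_0$ and $E$ are effective without common components. Put
$$C_1=\rho^*C+\lceil mE\rceil,\qquad\Delta_1=\Delta_0+\frac{\lceil mE\rceil-mE}{m}.\tag{4.1}$$
Then $(X_1,\Delta_1)$ is klt and $C_1\sim_{\mathbb Q}m(K_{X_1/Y}+\Delta_1+(f\rho)^*N)$. The sheaf $\mathcal E$, the section rings and the hypotheses are unchanged.

The next proposition is the Fujino–Mori construction. We also keep track of a fractional part, in order to treat every $m>1$.

**Proposition 4.1.** *After such modifications, $f$ factors as $X\xrightarrow{g}Z\xrightarrow{h}Y$, with $Z$ smooth and $\dim Z_\eta=\kappa(X_\eta,D)$. There are divisors $D_Z,B,M$ on $Z$ with the following properties.*

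*(a) For every rational $c>0$, we have $f_*\mathcal O(\lfloor cD\rfloor)=h_*\mathcal O(\lfloor cD_Z\rfloor)$ as sheaves of rational functions. In particular $D_Z$ is big on $Z_\eta$.*

*(b) We have $D_Z\sim_{\mathbb Q}K_{Z/Y}+B+M+h^*N$. The pair $(Z,B)$ is klt, and the fractional part of $mD_Z$ satisfies $\{mD_Z\}\le B$.*

*(c) There are a fibration $p\colon Z\to S$ with $S$ smooth and a nef divisor $L$ on $S$, such that $M\sim_{\mathbb Q}p^*L$ and $K_S+jL$ is big for $j\gg0$. In case (ii), $L$ can be taken big.*

*Proof.* **Choice of models.** We may assume that $X$ is smooth, that $\operatorname{Supp}\Delta\cup\operatorname{Supp}C$ is snc, and that the relative Iitaka fibration of $D$ is a morphism $g\colon X\to Z$.

On the generic fibre of $g$, the divisor $D$ is effective of Iitaka dimension zero, and $0\le\lceil D-\Delta\rceil\le\lceil D\rceil$. So $\Delta-D$ satisfies the conditions of (CB) on that fibre.

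In case (ii), the pushforward of $D$ to a good minimal model of $X_\eta$ is effective and semiample. It is therefore zero on the generic fibre of its own fibration. So the generic fibre of $(X,\Delta-D)\to Z$ is crepant birational to a pair with effective boundary.

It follows that (c) holds on all sufficiently high snc models of $Z$, by Theorem 5.1 below in case (i) and by (CB) in case (ii).

Choose a small dense open $Z^0\subset Z$ over which $(X,\operatorname{Supp}\Delta\cup\operatorname{Supp}C)$ is relatively snc. Modify $Z$ outside $Z^0$ so that it is such a high model, $Z\setminus Z^0$ is an snc divisor, and the strict transform of $X$ is flat over $Z$. Resolve this strict transform without changing it over $Z^0$, and apply (4.1). Now every $g$-exceptional divisor is exceptional over the previous model of $X$.

Define $D_Z$ by
$$\operatorname{coeff}_QD_Z=\min_E\frac{\operatorname{coeff}_ED}{\operatorname{coeff}_E\,g^*Q},$$
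where $E$ runs over the prime divisors that dominate $Q$.

**Proof of (a).** Work over an open subset of $Y$. A function $\varphi$ with $\operatorname{div}\varphi+cD\ge0$ is constant on the generic fibre of $g$, so it lies in $\mathbb C(Z)$.

For $\varphi\in\mathbb C(Z)$, the condition $\operatorname{div}\varphi+cD_Z\ge0$ says exactly that $\operatorname{div}\varphi+cD\ge0$ away from the $g$-exceptional divisors. This implies the same inequality on the previous model of $X$. By (4.1), it then holds on $X$.

**Proof of (b).** Put $R=D-g^*D_Z$. Then
$$K_X+\Delta-R\sim_{\mathbb Q}g^*(D_Z+h^*K_Y-h^*N).$$
Applying (CB) to $\Psi=\Delta-R$ gives the formula for $D_Z$, with $B$ supported on $Z\setminus Z^0$.

Fix a prime divisor $Q\subset Z$, and let $b$ be its coefficient in $B$. Over the generic point of $Q$ we have $R\ge0$, so $b<1$. Let $E$ attain the minimum above, and let $k$ be its multiplicity in $g^*Q$. Since $E$ does not occur in $R$, the threshold is at most $1/k$. Thus $b\ge1-1/k\ge0$, and $(Z,B)$ is klt.

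Finally,
$$\operatorname{coeff}_Q(mD_Z)=\tfrac1k\operatorname{coeff}_EC\in\tfrac1k\mathbb Z.$$
Its fractional part is therefore at most $1-1/k\le b$. ∎

We now absorb $M$ into the boundary. In case (i) this is the interpolation argument of [O4].

**Lemma 4.2.** *There are a rational $\varepsilon$ with $0\le\varepsilon<m-1$ and a divisor $\Theta\ge B+h^*N$, such that $(Z_\eta,\Theta_\eta)$ is klt and*
$$K_{Z/Y}+\Theta\sim_{\mathbb Q}(1+\varepsilon)D_Z.$$

*Proof.* In case (ii), $L$ is nef and big. By Kodaira's lemma and Bertini, there is an effective $M_0\sim_{\mathbb Q}M$ with $(Z,B+M_0)$ klt. Take $\varepsilon=0$ and $\Theta=B+M_0+h^*N$.

In case (i), choose $j>1$ and an ample $A$ on $S$ with $K_S+jL-A$ big. Choose a rational $c\in(0,1)$ such that $K_Z+B+cM$ is still big on $Z_\eta$.

For each rational $\delta>0$, the divisor $p^*(cL+\delta A)$ is semiample. Adding a general effective representative of it to $B$ gives a klt boundary. Theorem 3.1(a) and $K_Y\succeq0$ then yield
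$$K_Z+B+cM+\delta p^*A\succeq0.\tag{4.2}$$
In particular $K_Z+B\succeq0$ on the generic fibre of $p$. Lemma 2.1 gives
$$K_Z+B+jM-p^*A\succeq0.\tag{4.3}$$

Write $1=\beta c+(1-\beta)j$ with $0<\beta<1$. Choose $\delta$ so small that $\delta_1=1-\beta-\beta\delta$ is positive. Add together $\beta$ times (4.2), $1-\beta$ times (4.3), and $h^*(N-K_Y)\succeq0$. The result is
$$D_Z\sim_{\mathbb Q}\delta_1p^*A+E_1\qquad\text{for some }E_1\ge0.$$

For small $\varepsilon>0$, the pair $(Z,B+\varepsilon E_1)$ is klt and $L+\varepsilon\delta_1A$ is ample. Take a general effective $M_0\sim_{\mathbb Q}p^*(L+\varepsilon\delta_1A)$, and put $\Theta=B+\varepsilon E_1+M_0+h^*N$. ∎

*Proof of Theorem B.* Put
$$\mu=\frac m{1+\varepsilon}>1,\qquad C_Z=\lfloor mD_Z\rfloor,\qquad\Phi=\{mD_Z\}.$$
Then $0\le\Phi\le B\le\Theta$ and $C_Z\sim_{\mathbb Q}\mu(K_{Z/Y}+\Theta)-\Phi$.

By Proposition 4.1(a), we have $\mathcal E=h_*\mathcal O(C_Z)$. By the same statement, $D$ and $K_{Z/Y}+\Theta$ have the same section rings up to truncation, both globally and over $\eta$. In particular they have the same Iitaka field. Since $h^*N\le\Theta$, every assertion now follows from Theorem 3.1. ∎

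*Proof of Theorem A.* Apply Theorem B(i) with $\Delta=0$, $N=K_Y$ and $C=mK_X$. Part (1) gives the first equality. Since $0\preceq K_Y\preceq\lambda$, we have $\kappa(\lambda+K_Y)=\kappa(\lambda)$, which is the second. ∎

## 5. Adjoint positivity of Hodge lines

This section is independent of §§3–4 and has its own notation.

Let $\mathbb V$ be a polarizable rational variation of Hodge structure with an integral lattice, on a smooth quasi-projective variety $Z^0$. Suppose that $F^{w+1}=0$. Let $\mathbb W\subset\mathbb V_{\mathbb C}$ be a complex subvariation such that $\mathcal L=F^w\mathbb W$ has rank one. We call $\mathcal L$ a *Hodge line*. It defines a holomorphic map $\phi$ from the universal cover of $Z^0$ to $\mathbb P(\mathbb W_0)$, the space of lines in a reference fibre.

On an snc compactification $Z$ of $Z^0$, the line has a *canonical extension* $M\in\operatorname{Pic}(Z)_{\mathbb Q}$. It is the class that pulls back to Schmid's extension on covers with unipotent local monodromy. We use two standard properties [Sc], [Ka81], [CKS], [Ko87, §5].

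* $M$ is nef and is compatible with tensor powers and dominant pullbacks.
* The numerical dimension $\nu(M)$ equals the generic rank of $\phi$. Indeed, the curvature of the Hodge metric is semipositive with kernel $\ker d\phi$, and its powers compute the intersection numbers of $M$.

The next theorem is due to OpenAI [O1, O4]. In [O4] it is stated for $\mathbb W=\mathbb V_{\mathbb C}$. We need it for a summand, and we follow their method.

**Theorem 5.1.** *After shrinking $Z^0$, there are an snc compactification $Z$, a fibration $p\colon Z\to S$ with $S$ smooth, and a nef divisor $L$ on $S$, such that $M\sim_{\mathbb Q}p^*L$ and $K_S+jL$ is big for all $j\gg0$.*

*Proof.* **Step 1: making monodromy faithful on the line.** By Deligne's semisimplicity theorem [De87, 1.13], we may assume that $\mathbb W$ has irreducible monodromy. By analytic continuation, the lines $\phi(z)$ over any nonempty open set then span $\mathbb W_0$. So a monodromy transformation that fixes all these lines is a scalar on $\mathbb W_0$.

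Since $\det\mathbb W$ has finite monodromy [De71, 4.2.8], all such scalars are $n$-th roots of unity for one $n$. Replace $\mathbb W$ by the irreducible summand of $\mathbb W^{\otimes n}$ containing $\mathcal L^{\otimes n}$. Replace $\mathbb V$ by the rational isotypic component of $\mathbb V^{\otimes n}$ containing that summand. This multiplies $M$ by $n$.

The local system $\mathbb V_{\mathbb C}$ is now a sum of Galois conjugates of $\mathbb W$. We obtain:

$(*)$ *An element of the monodromy group of $\mathbb V$ that fixes $\phi(z)$ for all $z$ in a nonempty open set is the identity.*

**Step 2: the base $S$.** The image of the period map of $\mathbb V$ is algebraic, as is the map onto it [BBT, Theorem 1.1]. Let $\mathbb C(S)$ be the algebraic closure of its function field in $\mathbb C(Z^0)$. After shrinking, we get a smooth map $Z^0\to S^0$ which is a topological fibre bundle with connected fibres.

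The Hodge filtration is flat along these fibres. Their monodromy is a normal subgroup fixing every $\phi(z)$, so it is trivial by $(*)$. Hence $\mathbb V$, $\mathbb W$ and $\mathcal L$ descend to $S^0$, where the period map is generically immersive.

Choose compatible snc compactifications $p\colon Z\to S$, and let $L$ be the canonical extension on $S$. Then $L$ is nef and $M\sim_{\mathbb Q}p^*L$.

Let $D_1$ be the sum of the boundary components of $S$ with nontrivial local monodromy. The variation extends to $S\setminus D_1$, so $K_S+D_1$ is big [BC, Theorem 1.1]. It remains to replace $D_1$ by a multiple of $L$.

Put $\nu=\nu(L)$. If $\nu=0$, then $\phi$ is constant, $D_1=0$ by $(*)$, and we are done. Assume $\nu>0$, and fix a component $P$ of $D_1$ with local monodromy $\gamma\ne1$. Steps 3 and 4 show that $\nu(L|_P)<\nu$.

**Step 3: the limiting line.** Near a general point of $P$, take coordinates $(e^{2\pi i\zeta},z)$, the first of which is an equation for $P$. Choose $r$ with $\gamma^r$ unipotent, and put $N=\frac1r\log\gamma^r$. The nilpotent orbit theorem [Sc] gives
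$$\phi(\zeta,z)=\bigl[e^{\zeta N}a(e^{2\pi i\zeta/r},z)\bigr],$$
with $a$ holomorphic and nowhere zero.

Let $b$ be maximal with $N^ba(0,z)\not\equiv0$. Near a general $z$, we have locally uniform convergence
$$\phi(\zeta,z)\longrightarrow\phi_\infty(z):=[N^ba(0,z)]$$
as $\operatorname{Im}\zeta\to\infty$ with $\operatorname{Re}\zeta$ bounded. Since $\phi(\zeta+1,z)=\gamma\phi(\zeta,z)$, every $\phi_\infty(z)$ is fixed by $\gamma$.

We claim that
$$\nu(L|_P)\le\operatorname{rank}\phi_\infty.\tag{5.1}$$
To prove this we may pass to a Kawamata cover, and so assume unipotent local monodromy.

The vector $a(0,z)$ spans $F^w\cap\mathbb W_0$ in the limit mixed Hodge structure. The projector onto $\mathbb W_0$ respects Deligne's bigrading. So $a(0,z)$ lies in a single piece of that bigrading, say of weight $k$, with weights centred at zero. Since $F^{w+1}=0$ and $N$ has type $(-1,-1)$, its class in $\operatorname{Gr}_k$ is primitive. Hence $k\ge0$, $N^ka(0,z)\ne0$ and $N^{k+1}a(0,z)=0$. Thus $k=b$.

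On the open stratum of $P$, the graded piece $\operatorname{Gr}_b$ is a polarizable variation. Its Deligne extension is $\operatorname{Gr}_b$ of the restriction to $P$ of the Deligne extension of $\mathbb V$ [Sc], [CKS]. The class of $a(0,z)$ spans a Hodge line in this variation. Let $L_b$ be its extension.

There is a nonzero map $L|_P\to L_b$. Both bundles are nef, so $\nu(L|_P)\le\nu(L_b)$. Under the isomorphism $N^b\colon\operatorname{Gr}_b\to\operatorname{Gr}_{-b}$, the map to projective space defined by this Hodge line is a linear projection of $\phi_\infty$. This proves (5.1).

**Step 4: the rank drops.** Suppose that $\operatorname{rank}\phi_\infty\ge\nu$. Restrict $z$ to a small $\nu$-dimensional polydisc. Choose affine coordinates $(x,y)$ on a chart of $\mathbb P(\mathbb W_0)$, with $x\in\mathbb C^\nu$, so that $x\circ\phi_\infty$ is biholomorphic onto its image.

For $|\operatorname{Re}\zeta|<1$ and $\operatorname{Im}\zeta\gg0$, the map $x\circ\phi(\zeta,\cdot)$ has an inverse on a fixed ball, depending holomorphically on $\zeta$. In the coordinates $(\zeta,x)$, the restricted map $\phi$ takes the form $(x,y(\zeta,x))$. Its rank is at most $\nu$, so $y$ is independent of $\zeta$. Letting $\operatorname{Im}\zeta\to\infty$, we see that its image lies in the image of $\phi_\infty$, which $\gamma$ fixes pointwise.

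The restricted map already has the maximal rank $\nu$. By the constant rank theorem, $\phi$ therefore sends a whole open set into the fixed locus of $\gamma$. This contradicts $(*)$. Together with (5.1), it shows that $\nu(L|_P)<\nu$.

**Step 5: removing the boundary.** Put $s=\dim S$, and let $A$ be any ample divisor on $S$. Choose $A'$ so that $A'-A$ and $A'-A+P$ are integral and very ample. For divisible $q$ and $0\le i<q$,
$$h^0\bigl(P,q(A+jL)-iP\bigr)\le h^0\bigl(P,q(A'+jL)\bigr).$$
Subtracting $P$ one copy at a time gives
$$\operatorname{vol}(A+jL-P)\ge(A+jL)^s-s\,(A'+jL)^{s-1}\cdot P.$$
As polynomials in $j$, the first term has degree $\nu$ with positive leading coefficient, and the second has degree $\nu(L|_P)<\nu$. So $A+jL-P$ is big for $j\gg0$.

Write $K_S+D_1$ as an ample divisor plus an effective one, and divide the ample part equally among the components $P$ of $D_1$. Summing over them shows that $K_S+jL$ is big for $j\gg0$. ∎

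## 6. Sharpness and a further consequence

**The condition $m>1$ is necessary.** Let $Y$ and $E$ be elliptic curves, and let $Y_1\to Y$ be a ramified double cover. Put $X=(E\times Y_1)/(\mathbb Z/2)$, where the group acts on $E$ by a nonzero translation. Then $\kappa(X)=1$ and $\kappa(F)=0$, but $f_*\omega_X\cong\mathcal O_Y$.

**The condition $\kappa(Y)\ge0$ is necessary in Theorem A.** A general pencil of plane sections of a smooth quartic surface gives a fibration over $\mathbb P^1$ with $\kappa(X)-\kappa(F)=-1$.

**Theorem B fails as stated for log canonical pairs.** Let $Y$ be an elliptic curve. Let $X$ be the blow-up of $\mathbb P^1\times Y$ at three points of one fibre, and let $F_0$ be the strict transform of that fibre. Let $\Delta$ be the sum of $F_0$ and the strict transforms of the three constant sections through these points.

Then $K_X+\Delta\sim A+F_0$, where $A$ is the pullback of $\mathcal O_{\mathbb P^1}(1)$. This divisor is big, because $A+\frac13F_0$ is nef with positive square. A binary quadratic form vanishing at three points is zero, so $f_*\mathcal O(2(K_X+\Delta))\cong\mathcal O_Y^{\oplus3}$. Formula (1) with $m=2$ would read $2=1+0$.

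**The smooth locus.** In Theorem A, suppose that $f$ is smooth over a dense open set $Y^0\subset Y$. The main theorem of [O3] gives $\kappa(X)\le\kappa(F)+\bar\kappa(Y^0)$, where $\bar\kappa$ is the logarithmic Kodaira dimension. Granting that preprint, Theorem A yields
$$\kappa(Y)\le\kappa\bigl(Y,\det f_*\omega_X^{\otimes m}\bigr)\le\bar\kappa(Y^0).$$
For $m\ge2$, this extends [Me, Theorem 1.6] to every base of nonnegative Kodaira dimension.
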